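\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sn}{\mathbb{S}_n}
\newcommand{\Gn}{\mathbb{G}_n}
\newcommand{\PS}{\overline{\mathbb{S}}_n}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Cone}{Cone}

\title{Counterexamples to the chromatic vanishing conjecture\\ at every prime}
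\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The chromatic vanishing conjecture asserts that the cohomology of the Morava stabilizer group with coefficients in the Lubin--Tate ring comes entirely from the constants. We show that it is false at height $p(p-1)$ for every odd prime $p$, and at height $4$ for $p=2$.
\end{abstract}

\section{Introduction}

Let $p$ be a prime number and $n\ge 1$ an integer. Put $k=\F_{p^n}$ and $W=W(k)$, and let $\Gamma$ be the Honda formal group law of height $n$ over $k$. By Lubin and Tate \cite{LT66}, the deformations of $\Gamma$ are classified by a ring
\[
 E_0\cong W[[u_1,\ldots,u_{n-1}]].
\]
The Morava stabilizer group $\Sn=\mathrm{Aut}(\Gamma)$ acts on $E_0$, and so does its extension $\Gn=\Sn\rtimes\Gal(k/\F_p)$. The continuous cohomology $H^*(\Gn,E_0)$ is the part of internal degree $0$ in the $E_2$-term of the spectral sequence which computes the homotopy groups of the $K(n)$-local sphere.

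Although the action on $E_0$ is very complicated, it has been expected that only the subring $W$ contributes to the cohomology. This expectation is closely tied to the chromatic splitting conjecture of Hopkins. It is known under the following name (see \cite[\S 1]{BGH}, \cite{BB}, \cite{Orbits}, \cite{BSSW}).

\begin{conj}[Chromatic vanishing conjecture]\label{conj:CVC}
For every $p$ and every $n$, the inclusions $W\subset E_0$ and $k\subset E_0/p$ induce isomorphisms
\[
 H^*(\Gn,W)\xrightarrow{\ \cong\ }H^*(\Gn,E_0),\qquad
 H^*(\Gn,k)\xrightarrow{\ \cong\ }H^*(\Gn,E_0/p).
\]
\end{conj}

The same statement for continuous homology is conjectured in \cite{Orbits}. For $n=1$ there is nothing to prove. For $n=2$, Conjecture \ref{conj:CVC} has been verified at all primes by explicit computation: see \cite{SY}, \cite{Beh} and \cite{Koh} for $p\ge 5$, \cite{HKM} and \cite{GHM} for $p=3$, and \cite{BGH} for $p=2$. At a general height, Barthel, Schlank, Stapleton and Weinstein proved it up to torsion.

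\begin{thm}[{\cite[Theorem B]{BSSW}}]\label{thm:BSSW}
For all $p$, $n$ and $i$, the map $H^i(\Gn,W)\to H^i(\Gn,E_0)$ is a split injection whose cokernel is killed by a power of $p$.
\end{thm}

What remains of Conjecture \ref{conj:CVC} is thus the vanishing of these torsion groups. In this paper we prove that, whatever $p$ is, they do not all vanish.

\begin{thm}[Main theorem]\label{thm:main}
Assume either that $p$ is odd and $n=p(p-1)$, or that $p=2$ and $n=4$. Then neither of the maps
\[
 H^*(\Gn,W)\to H^*(\Gn,E_0),\qquad H^*(\Gn,k)\to H^*(\Gn,E_0/p)
\]
is an isomorphism. The same is true for continuous homology.
\end{thm}

Here is the idea of the proof. Let $\fm$ be the maximal ideal of $E_0/p$. We have to show that $H^*(\Sn,\fm)\neq 0$. The center $\Z_p^\times$ of $\Sn$ acts trivially on $E_0$, so we may work with $\PS=\Sn/\Z_p^\times$. The advantage of $\PS$ is that it has more torsion than $\Sn$. Indeed, a $p$th root of a central element acts on $E_0$ as an operator of order dividing $p$, even if it has infinite order in $\Sn$. For odd $p$ and $n=p(p-1)$, the elements $\zeta_p$ and $(1+p)^{1/p}$ generate a subgroup $V\cong(\Z/p)^2$ of $\PS$ whose centralizer is a pro-$p$ group. We show that in such a situation a module has non-zero cohomology as soon as its restriction to $V$ has a trivial direct summand.

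To find a trivial summand in $\fm$, it is enough to find a $V$-invariant element of $\fm$ which does not vanish on the fixed subscheme of $V$. The ring $\Z_p[\zeta_p,(1+p)^{1/p}]$ is not a maximal order. Therefore $V$ fixes a point of the Lubin--Tate space at which one of the coordinates has very small valuation, and the norm of this coordinate under $V$ is the desired element. For $p=2$ we use $\sqrt{-1}$ and $\sqrt{-3}$. In this case the centralizer contains an element of order $3$, and we need two fixed points instead of one.

Our non-vanishing criterion is an analogue, for compact $p$-adic Lie groups, of results of Benson, Carlson and Robinson \cite{BCR} and Benson \cite{Ben95} on modules without cohomology over finite groups. Centralizers of finite subgroups of $\Sn$ itself were used to study its cohomology by Henn \cite{Hen} and Symonds \cite{Sym}. The fixed points that we use are the formal groups with multiplication by non-maximal orders constructed by Lubin \cite{Lub} and Gross \cite{Gro}.

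The proof does not use Theorem \ref{thm:BSSW}, nor any computation of the cohomology with trivial coefficients. On the other hand, it does not locate the degree in which the conjecture fails, and it treats only one height for each prime. In particular, it says nothing about the range $p>n+1$, in which $H^*(\Gn,k)$ has been determined (\cite{KS}, \cite{DL}).

The paper is organized as follows. Section \ref{sec:criterion} contains the non-vanishing criterion, which is purely group-theoretic. In Section \ref{sec:odd}, we translate it into a condition on fixed points in the Lubin--Tate space, and verify this condition for odd $p$. Section \ref{sec:two} deals with the case $p=2$.

\medbreak
\noindent{\bfseries Notation}\quad
Cohomology and homology of profinite groups are always continuous. For a profinite $\F_p$-vector space $M$, we write $M^\vee$ for the discrete space of continuous linear forms on $M$. For a complete discrete valuation field $L$, we denote its ring of integers by $\cO_L$. If $L$ is a finite extension of $\Q_p$, then $\breve{L}$ denotes the completion of its maximal unramified extension. The valuation $v$ is normalized by $v(p)=1$.

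\section{Non-vanishing of continuous cohomology}\label{sec:criterion}

\subsection{Review of Quillen's theorems}

For a profinite group $H$, let $R(H)=\bigoplus_iH^{2i}(H,\F_p)$. It is a commutative $\F_p$-algebra. For an elementary abelian $p$-group $V$, let $S(V)$ be the quotient of $R(V)$ by its nilradical. This is an integral domain, in which the first Chern class $c_1(\chi)$ of every non-trivial character $\chi\colon V\to\mathbb{C}^\times$ is non-zero.

\begin{thm}[\cite{Qui}]\label{thm:Quillen}
Let $V$ be an elementary abelian $p$-group.
\begin{enumerate}
 \item Let $Z$ be a compact $p$-adic Lie group containing $V$ as a central subgroup. Assume that every element of order $p$ of $Z$ lies in $V$. Then the kernel of $R(Z)\to S(V)$ consists of nilpotent elements, and for every $s\in S(V)$ there exists $m\ge 0$ such that $s^{p^m}$ lies in the image.
 \item Let $H$ be a profinite group and $\iota,\iota'\colon V\to H$ injective homomorphisms. If they induce the same map $R(H)\to S(V)$, then they are conjugate by an element of $H$.
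\end{enumerate}
\end{thm}

The assertion (i) is a special case of the $F$-isomorphism theorem for compact $p$-adic Lie groups \cite[\S 13]{Qui}. For finite $H$, the assertion (ii) is the stratification theorem \cite[\S 10]{Qui} applied to a geometric generic point of $\operatorname{Spec}S(V)$. The profinite case follows by applying this to all sufficiently large finite quotients of $H$ and using compactness.

\subsection{Discrete coefficients}

In the rest of this section, $G$ denotes a compact $p$-adic Lie group.

\begin{defn}\label{defn:admissible}
Let $V$ be an elementary abelian $p$-subgroup of $G$, $Z$ its centralizer in $G$, and $\mu$ a finite normal subgroup of $Z$ of order prime to $p$. We say that the pair $(V,\mu)$ is \emph{admissible} if every element of order $p$ of $Z$ lies in $V$, and $Z/\mu$ is a pro-$p$ group.
\end{defn}

\begin{prop}\label{prop:discrete}
Let $(V,\mu)$ be an admissible pair and $N$ a discrete $\F_p[G]$-module. Assume that the $V$-module $N^\mu$ has the trivial module $\F_p$ as a direct summand. Then $H^*(G,N)\neq 0$.
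\end{prop}

Let $\fp$ be the kernel of $R(Z)\to S(V)$, which is a prime ideal. We regard $H^*(Z,N)=\bigoplus_iH^i(Z,N)$ as an $R(Z)$-module, and write $H^*(Z,N)_\fp$ for its localization at $\fp$. Proposition \ref{prop:discrete} is the combination of the next two lemmas.

\begin{lem}\label{lem:centralizer}
Under the assumptions of Proposition \ref{prop:discrete}, we have $H^*(Z,N)_\fp\neq 0$.
\end{lem}

\begin{proof}
Suppose that $H^*(Z,N)_\fp=0$. Since $Z/\mu$ is a pro-$p$ group, every finite discrete $\F_p[Z/\mu]$-module $X$ is a successive extension of trivial modules. Hence $H^*(Z,N\otimes X)_\fp=0$. Passing to the inductive limit, we obtain the same for every discrete $\F_p[Z/\mu]$-module $X$.

Let $X$ be the space of locally constant functions $Z/V\mu\to\F_p$. Shapiro's lemma gives $R(Z)$-linear isomorphisms
\[
 H^*(Z,N\otimes X)\cong H^*(V\mu,N)\cong H^*(V,N^\mu).
\]
By assumption, the right-hand side contains $H^*(V,\F_p)$ as an $R(Z)$-submodule. The element $1\in H^0(V,\F_p)$ is not killed by any element of $R(Z)\setminus\fp$. This is a contradiction.
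\end{proof}

\begin{lem}\label{lem:transfer}
Let $(V,\mu)$ be an admissible pair and $N$ a discrete $\F_p[G]$-module. If $H^*(G,N)=0$, then $H^*(Z,N)_\fp=0$.
\end{lem}

\begin{proof}
Take $y\in H^*(Z,N)$. Since $N$ is discrete, $y$ is the restriction of a class $\widetilde{y}\in H^*(H,N)$ for some open subgroup $H$ of $G$ containing $Z$. Fix a set $\Sigma$ of representatives of the finite set $Z\backslash G/H$ such that $1\in\Sigma$. For $g\in\Sigma$, put $Z_g=Z\cap gHg^{-1}$, and let $c_g$ denote the pull-back on cohomology by the homomorphism $Z_g\to H$; $z\mapsto g^{-1}zg$. For every $\tau\in R(H)$, the double coset formula gives
\begin{equation}\label{eq:Mackey}
 \sum_{g\in\Sigma}\cores_{Z_g}^Z\bigl(c_g(\tau)\,c_g(\widetilde{y})\bigr)=\res^G_Z\cores_H^G(\tau\widetilde{y})=0.
\end{equation}

Let $\Sigma'$ be the set of $g\in\Sigma$ such that $V\subset Z_g$. First we show that the terms with $g\notin\Sigma'$ vanish in $H^*(Z,N)_\fp$. For such $g$, choose a non-trivial character $\chi$ of $VZ_g/Z_g\cong V/(V\cap Z_g)$. Let $e\in R(Z)$ be the top Chern class of the complex representation $\Ind_{VZ_g}^Z\chi$. This representation has a non-zero $Z_g$-fixed vector, so $e$ restricts to $0$ on $Z_g$. By the projection formula, $e$ kills the image of $\cores_{Z_g}^Z$. On the other hand, $V$ is central in $Z$, so the restriction of $e$ to $V$ is a power of $c_1(\chi|_V)$. Thus $e\notin\fp$, as desired.

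For $g\in\Sigma'$, let $\varphi_g\colon R(H)\to S(V)$ be the ring homomorphism induced by $V\to H$; $x\mapsto g^{-1}xg$. If $\varphi_g=\varphi_1$, then Theorem \ref{thm:Quillen} (ii) gives $h\in H$ such that $gh\in Z$, and therefore $g=1$. Let $\psi_1,\ldots,\psi_r$ be the distinct homomorphisms among the $\varphi_g$, numbered so that $\psi_1=\varphi_1$, and put
\[
 y_i=\sum_{g\in\Sigma',\ \varphi_g=\psi_i}\cores_{Z_g}^Z c_g(\widetilde{y}).
\]
We have just seen that $y_1=y$.

By Dedekind's lemma, $\psi_1,\ldots,\psi_r$ are linearly independent over the fraction field of $S(V)$. Hence there exist $\tau_1,\ldots,\tau_r\in R(H)$ such that $\Delta=\det(\psi_i(\tau_j))$ is non-zero. By Theorem \ref{thm:Quillen} (i) for $Z$, we can find $m\ge 0$ and $t_{ij}\in R(Z)$ whose image in $S(V)$ is $\psi_i(\tau_j)^{p^m}$. If $\varphi_g=\psi_i$, then $\res^Z_{Z_g}(t_{ij})-c_g(\tau_j^{p^m})$ is nilpotent by Theorem \ref{thm:Quillen} (i) for $Z_g$. After replacing $m$ by $m+m'$ and $t_{ij}$ by $t_{ij}^{p^{m'}}$ for a large $m'$, we may assume that all these differences are $0$. Then \eqref{eq:Mackey} for $\tau=\tau_j^{p^m}$ and the projection formula give
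\[
 \sum_{i=1}^rt_{ij}\,y_i=0\quad\text{in }H^*(Z,N)_\fp\qquad(1\le j\le r).
\]
The image of $\det(t_{ij})$ in $S(V)$ is $\Delta^{p^m}\neq 0$, so the matrix $(t_{ij})$ is invertible over $R(Z)_\fp$. Therefore $y=y_1$ vanishes in $H^*(Z,N)_\fp$.
\end{proof}

\subsection{Profinite coefficients}

We pass from discrete modules to profinite ones by Poincar\'e duality. Since $G$ has $p$-torsion, we also need the following known fact on finite groups (cf.\ \cite{BCR}). We include a proof, because our modules are not finitely generated.

\begin{lem}\label{lem:finite}
Let $Q$ be a finite group and $L$ a bounded complex of $\F_p[Q]$-modules. If the hyperhomology $H_*(Q,L)$ is zero, then the hypercohomology $H^*(Q,L)$ is zero.
\end{lem}

\begin{proof}
Let $\xi_1,\ldots,\xi_r$ be a homogeneous system of parameters of $R(Q)$, of degrees $d_1,\ldots,d_r>0$. We regard $\xi_i$ as a morphism $\F_p\to\F_p[d_i]$ in the derived category of $\F_p[Q]$, and put
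\[
 C_i=\Cone(\xi_1)\otimes\cdots\otimes\Cone(\xi_i),\qquad C_0=\F_p.
\]
The support variety of $C_r$ is the common zero locus of the $\xi_i$, namely the origin. Hence $C_r$ is a perfect complex (see \cite[\S 5.7, \S 5.9]{Ben91}). It follows that $L\otimes C_r$ is isomorphic to a bounded complex of projective modules, so that its hyperhomology and its hypercohomology agree. Since $L\otimes C_r$ is built from shifts of $L$ by taking cones, both are zero.

Suppose that $H^*(Q,L\otimes C_i)=0$ for some $i\ge 1$. Then multiplication by $\xi_i$ is a bijection of positive degree on $H^*(Q,L\otimes C_{i-1})$. As this graded group is bounded below, it is zero. By descending induction we obtain $H^*(Q,L)=0$.
\end{proof}

\begin{lem}\label{lem:duality}
There exists a continuous character $\varepsilon\colon G\to\F_p^\times$ with the following property. If a profinite $\F_p[[G]]$-module $M$ satisfies $H^*(G,M)=0$, then $H^*(G,M^\vee\otimes\varepsilon^{-1})=0$.
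\end{lem}

\begin{proof}
By Lazard \cite[V.2.5.8]{Laz}, $G$ has an open normal pro-$p$ subgroup $U$ which is a Poincar\'e group of dimension $d=\dim G$. Put $Q=G/U$, and let $\varepsilon$ be the character by which $Q$ acts on the line $H^d(U,\F_p)$. The complex $L=R\Gamma(U,M^\vee\otimes\varepsilon^{-1})$ is bounded. In the derived category of $\F_p[Q]$, the cup product gives a pairing
\[
 R\Gamma(U,M)\otimes L\to R\Gamma(U,\varepsilon^{-1})\to\F_p[-d].
\]
It induces an isomorphism $R\Gamma(U,M)\cong\Hom_{\F_p}(L,\F_p)[-d]$. Indeed, this is Poincar\'e duality if $M$ is finite. The general case follows by passing to the limit, since $U$ has finite cohomology groups with finite coefficients.

Applying $R\Gamma(Q,-)$, we see that $H^i(G,M)$ is the dual of $H_{i-d}(Q,L)$ for every $i\in\Z$. Therefore $H^*(G,M)=0$ implies $H_*(Q,L)=0$. By Lemma \ref{lem:finite}, we conclude that $H^*(G,M^\vee\otimes\varepsilon^{-1})=H^*(Q,L)=0$.
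\end{proof}

\begin{thm}\label{thm:criterion}
Let $(V,\mu)$ be an admissible pair in $G$ such that the order of $\mu$ is prime to $p-1$. Let $M$ be a profinite $\F_p[[G]]$-module. Assume that there exist an element $f\in M$ fixed by $V$ and $\mu$, and an element $\lambda\in M^\vee$ fixed by $V$, such that $\lambda(f)\neq 0$. Then $H^*(G,M)\neq 0$ and $H^*(G,M^\vee)\neq 0$.
\end{thm}

\begin{proof}
Averaging $\lambda$ over $\mu$ changes neither its $V$-invariance nor the value $\lambda(f)$. Thus we may assume that $\lambda\in(M^\vee)^\mu$. Then $\F_p\lambda$ is a trivial direct summand of the $V$-module $(M^\vee)^\mu$, a complement being the kernel of the evaluation at $f$. The character $\varepsilon$ of Lemma \ref{lem:duality} is trivial on $V\mu$, whose order is prime to $p-1$. Hence Proposition \ref{prop:discrete} applies to both $M^\vee$ and $M^\vee\otimes\varepsilon^{-1}$. Now the theorem follows from Lemma \ref{lem:duality}.
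\end{proof}

\section{Proof of the main theorem for odd $p$}\label{sec:odd}

\subsection{Review of the Lubin--Tate deformation theory}

In this subsection $p$ and $n$ are arbitrary. The ring $\End(\Gamma)=\End(\Gamma_{\overline{k}})$ is the maximal order $\cO_D$ of a central division algebra $D$ over $\Q_p$ with invariant $1/n$. We have $\Sn=\cO_D^\times$.

Let $B$ be a complete noetherian local $W(\overline{k})$-algebra with residue field $\overline{k}$. A deformation of $\Gamma$ over $B$ is a formal group law $\Phi$ over $B$ together with an isomorphism between its reduction and $\Gamma_{\overline{k}}$. By \cite{LT66}, isomorphism classes of deformations correspond to local $W$-algebra homomorphisms $z\colon E_0\to B$. The group $\Sn$ acts by changing the isomorphism.

The reduction map $\End(\Phi)\to\cO_D$ is injective, and we regard it as an inclusion. By the definition of the action,
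\begin{equation}\label{eq:fixed}
 z\circ g=z\quad\text{for every } g\in\End(\Phi)^\times\subset\Sn.
\end{equation}
In particular, $\Z_p^\times$ acts trivially on $E_0$, and the action factors through the compact $p$-adic Lie group $\PS=\Sn/\Z_p^\times$. Recall that $\fm$ denotes the maximal ideal of $E_0/p$. It is a profinite $\F_p[[\PS]]$-module.

\begin{prop}\label{prop:reduction}
Assume that the following data exist:
\begin{itemize}
 \item an admissible pair $(V,\mu)$ in $\PS$ such that the order of $\mu$ is prime to $p-1$,
 \item a continuous homomorphism $\theta$ from $E_0/p$ to a discrete ring such that $\theta\circ g=\theta$ for every $g\in V$,
 \item and an element $f\in\fm$, fixed by $V$ and $\mu$, such that $\theta(f)\neq 0$.
\end{itemize}
Then the conclusion of Theorem \ref{thm:main} holds for $(p,n)$.
\end{prop}

\begin{proof}
Composing $\theta$ with an $\F_p$-linear form which does not kill $\theta(f)$, we obtain a $V$-invariant element $\lambda\in\fm^\vee$ with $\lambda(f)\neq 0$. Let $M$ be $\fm$ or $\fm^\vee$. By Theorem \ref{thm:criterion}, we have $H^*(\PS,M)\neq 0$. Let $i_0$ be the least integer such that $H^{i_0}(\PS,M)\neq 0$.

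Since $\Z_p^\times$ is central and acts trivially on $M$, the Hochschild--Serre spectral sequence has the form
\[
 E_2^{i,j}=H^i(\PS,M)\otimes H^j(\Z_p^\times,\F_p)\Longrightarrow H^{i+j}(\Sn,M).
\]
As $E_2^{i,j}=0$ for $i<i_0$, we obtain $H^{i_0}(\Sn,M)\cong H^{i_0}(\PS,M)\neq 0$. Thus $H^*(\Sn,\fm)$ is non-zero, and so is $H_*(\Sn,\fm)$, which is dual to $H^*(\Sn,\fm^\vee)$.

The group $\Gal(k/\F_p)$ acts semilinearly on these $k$-vector spaces. By Galois descent, $H^*(\Sn,\fm)\cong k\otimes_{\F_p}H^*(\Gn,\fm)$, and similarly for homology. Since $E_0/p=k\oplus\fm$ as a $\Gn$-module, the inclusion $k\subset E_0/p$ induces an isomorphism neither on $H^*(\Gn,-)$ nor on $H_*(\Gn,-)$. Finally, $W$ and $E_0$ are $p$-torsion free. By the five lemma, the same is therefore true for $W\subset E_0$.
\end{proof}

\subsection{Formal groups with multiplication by an order}

Fix a formal group law over $E_0$ representing the universal deformation, and let $a\in E_0$ be the coefficient of $X^{p^{n-1}}$ in its $p$-series. Since $\Gamma$ has height $n$, the element $a$ lies in the maximal ideal of $E_0$. The following computation is a higher-dimensional version of the one in \cite[\S 5]{Gro}.

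\begin{prop}\label{prop:valuation}
Let $F$ be a totally ramified extension of $\Q_p$ of degree $n$, and $\Lambda\subset\cO_F$ a $\Z_p$-order of $F$. Then there exist a finite extension $L$ of $\breve{F}$, a deformation $\Phi$ of $\Gamma$ over $\cO_L$ and a $\Z_p$-algebra embedding $\Lambda\to\End(\Phi)$ such that the corresponding point $z\colon E_0\to\cO_L$ satisfies
\[
 v(z(a))=\frac{1}{n\,[\cO_F:\Lambda]}.
\]
\end{prop}

\begin{proof}
Let $\varpi$ be a uniformizer of $F$, and $\Phi_0$ the formal $\cO_F$-module over $\cO_F$ with $[\varpi](X)=\varpi X+X^p$ (see \cite{LT65}). We identify the $\cO_F$-module of its torsion points with $F/\cO_F$. For $j\ge 1$, a point which is killed by $\varpi^j$ but not by $\varpi^{j-1}$ has valuation
\[
 \nu_j=\frac{1}{n\,p^{j-1}(p-1)}.
\]

Take $c\ge 0$ such that $\varpi^c\cO_F\subset\Lambda$, and put $H=\varpi^{-c}\Lambda/\cO_F$. This is a $\Lambda$-stable subgroup of $F/\cO_F$ of order $p^c/[\cO_F:\Lambda]$. Let $L$ be a finite extension of $\breve{F}$ over which the points of $H$ are defined. By \cite[\S 1]{Lub}, there exists a formal group law $\Phi$ over $\cO_L$ such that
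\[
 \phi(X)=\prod_{h\in H}(X+_{\Phi_0}h)
\]
is an isogeny $\Phi_0\to\Phi$ with kernel $H$, and the action of $\Lambda$ descends to $\Phi$. The torsion points of $\Phi$ form the module $F/\varpi^{-c}\Lambda$. In particular $\Phi$ has height $n$, so its reduction is isomorphic to $\Gamma_{\overline{k}}$. Choosing an isomorphism, we obtain a point $z\colon E_0\to\cO_L$.

For $b\in\Lambda$, let $x_b$ be the torsion point $p^{-1}\varpi^{-c}b$ of $\Phi_0$. The zeros of the $p$-series of $\Phi$ are the $p^n$ points $\phi(x_b)$ with $b\in\Lambda/p\Lambda$. We have
\[
 v(\phi(x_b))=\sum_{h\in H}v(x_b+_{\Phi_0}h),
\]
and each $x_b+_{\Phi_0}h$ is of the form $x_{b'}$ with $b'\in b+p\Lambda$. If $b$ is a unit of $\cO_F$, every term of this sum is equal to $\nu_{n+c}$. Otherwise, every term is greater than $\nu_{n+c}$.

Since $F$ has residue field $\F_p$, exactly $p^n-p^{n-1}$ classes in $\Lambda/p\Lambda$ are of the first kind. Hence the Newton polygon of the $p$-series has a vertex with abscissa $p^{n-1}$, and the ordinate of this vertex is
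\[
 (p^n-p^{n-1})\cdot\frac{p^c}{[\cO_F:\Lambda]}\cdot\nu_{n+c}=\frac{1}{n\,[\cO_F:\Lambda]}.
\]
The Newton polygon does not change under an isomorphism of formal group laws. Therefore this number is equal to $v(z(a))$.
\end{proof}

\subsection{An elementary abelian subgroup of rank two}

Now assume that $p$ is odd and $n=p(p-1)$. Let $\zeta$ be a primitive $p$th root of unity and $\gamma$ a $p$th root of $1+p$. Put
\[
 F=\Q_p(\zeta,\gamma),\qquad \Lambda=\Z_p[\zeta,\gamma].
\]

\begin{lem}\label{lem:order}
The extension $F/\Q_p$ is totally ramified of degree $n$, and $[\cO_F:\Lambda]\ge p$.
\end{lem}

\begin{proof}
The element $\gamma-1$ is a root of the Eisenstein polynomial $(X+1)^p-(1+p)$. Thus $v(\gamma-1)=1/p$, while $v(\zeta-1)=1/(p-1)$. Since $[F:\Q_p]\le p(p-1)$, the first assertion follows.

The maximal ideal of the local ring $\Lambda$ is generated by $p$, $\zeta-1$ and $\gamma-1$. As $p\ge 3$, each of these has valuation at least $2/n$. Hence $\Lambda$ contains no uniformizer of $F$, and $\Lambda\neq\cO_F$.
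\end{proof}

Let $\Phi$ and $z\colon E_0\to\cO_L$ be as in Proposition \ref{prop:valuation}. The composite $\Lambda\to\End(\Phi)\subset\cO_D$ extends to an embedding of $F$ into $D$, by which we regard $F$ as a maximal subfield of $D$. Let $V$ be the subgroup of $\PS$ generated by the images of $\zeta$ and $\gamma$. Since $\zeta^p$ and $\gamma^p$ lie in $\Z_p^\times$, it is an elementary abelian $p$-group. It has order $p^2$, because $1+p$ is not a $p$th power in $\Z_p^\times$ and $\zeta\notin\Z_p^\times$.

\begin{lem}\label{lem:admissible-odd}
The pair $(V,\{1\})$ is admissible in $\PS$.
\end{lem}

\begin{proof}
Suppose that the image of $g\in\Sn$ centralizes $V$. For $x\in\{\zeta,\gamma\}$, we have $gxg^{-1}=cx$ with $c\in\Z_p^\times$. As $x^p$ is central, $c^p=1$ and thus $c=1$. Hence $g$ centralizes $F$, and lies in $F\cap\cO_D^\times=\cO_F^\times$. Therefore the centralizer of $V$ is $\cO_F^\times/\Z_p^\times$. It is a pro-$p$ group, because $F/\Q_p$ is totally ramified.

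Let $g\in\cO_F^\times$ satisfy $g^p\in\Z_p^\times$. Since $\Z_p^\times/(\Z_p^\times)^p$ is generated by $1+p$, we can write $g^p=(c\gamma^j)^p$ with $c\in\Z_p^\times$ and $j\in\Z$. Then $g=c\zeta^i\gamma^j$ for some $i$, and its image lies in $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for odd $p$]
By \eqref{eq:fixed}, we have $z\circ g=z$ for every $g\in V$. Let $\theta\colon E_0/p\to\cO_L/p$ be the reduction of $z$. Put
\[
 \widetilde{f}=\prod_{g\in V}g(a)\in E_0,
\]
and let $f\in\fm$ be its reduction, which is fixed by $V$. We have $z(\widetilde{f})=z(a)^{p^2}$. By Proposition \ref{prop:valuation} and Lemma \ref{lem:order},
\[
 v\bigl(z(\widetilde{f})\bigr)=\frac{p^2}{p(p-1)\,[\cO_F:\Lambda]}\le\frac{1}{p-1}<1.
\]
Hence $\theta(f)\neq 0$. In view of Lemma \ref{lem:admissible-odd}, we can apply Proposition \ref{prop:reduction}.
\end{proof}

\begin{rem}
Both generators of $V$ are needed in this argument. At height $p-1$ one may consider the subgroup generated by $\zeta$ alone, and at height $p$ the one generated by $\gamma$ alone. The orders $\Z_p[\zeta]$ and $\Z_p[\gamma]$ are maximal, and the corresponding norms have valuation $p/(p-1)$ and $1$, respectively. So they vanish modulo $p$. This is consistent with the truth of Conjecture \ref{conj:CVC} for $(p,n)=(3,2)$.
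\end{rem}

\section{The case $p=2$}\label{sec:two}

\subsection{The subgroup and its centralizer}

In this section we assume that $p=2$ and $n=4$. Let $\sqrt{-1}$ and $\omega$ be roots of unity of order $4$ and $3$, respectively. Put
\[
 K=\Q_2(\sqrt{-1}),\qquad \pi=1+\sqrt{-1},\qquad F=K(\omega),\qquad \sqrt{-3}=1+2\omega.
\]
Then $\pi$ is a uniformizer of $K$, we have $\pi^2\cO_K=2\cO_K$, and $F/K$ is the unramified quadratic extension. We fix an embedding of $F$ into $D$, whose image is a maximal subfield. Let $V\cong(\Z/2)^2$ be the subgroup of $\PS$ generated by $\sqrt{-1}$ and $\sqrt{-3}$, and $\mu\cong\Z/3$ the subgroup generated by $\omega$.

\begin{lem}\label{lem:admissible-two}
The pair $(V,\mu)$ is admissible in $\PS$.
\end{lem}

\begin{proof}
Let $Z$ be the centralizer of $V$, and $g\in\Sn$ a lift of an element of $Z$. For $x\in\{\sqrt{-1},\sqrt{-3}\}$ we have $gxg^{-1}=\pm x$, since $x^2$ is central. Hence $g$ normalizes $F$, and we obtain an exact sequence
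\[
 1\to\cO_F^\times/\Z_2^\times\to Z\to\Gal(F/\Q_2).
\]
The group $\cO_F^\times/\Z_2^\times$ is the direct product of $\mu$ and a pro-$2$ group, and $\Gal(F/\Q_2)$ has order $4$. Therefore $\mu$ is normal in $Z$, and $Z/\mu$ is a pro-$2$ group.

Suppose further that $g^2\in\Z_2^\times$. If $gxg^{-1}=-x$ for one of the two elements $x$, then $g$ and $x$ generate a quaternion algebra over $\Q_2$. In this case $D$ would be a tensor product of two quaternion algebras, which is impossible because its invariant has order $4$. Thus $g\in F$. Since $\Z_2^\times/(\Z_2^\times)^2$ is generated by $-1$ and $-3$, the image of $g$ lies in $V$.
\end{proof}

\subsection{Quasi-canonical liftings}

Through $\cO_K\subset\cO_D$, we regard $\Gamma_{\overline{k}}$ as a formal $\cO_K$-module of $\cO_K$-height $2$. Its deformations as a formal $\cO_K$-module are classified by a power series ring $B=\cO_{\breve{K}}[[t]]$ in one variable (see \cite[\S 4]{Dri}). Forgetting the $\cO_K$-action, we obtain a local $W$-algebra homomorphism
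\[
 \rho\colon E_0\to B.
\]

\begin{lem}\label{lem:coordinate}
There exists an eigenvector $u$ of $\mu$ in the maximal ideal of $E_0$ such that $B=\cO_{\breve{K}}[[\rho(u)]]$.
\end{lem}

\begin{proof}
Consider the non-trivial first order deformation given by $B\to\overline{k}[t]/(t^2)$. The underlying deformation of the formal group is also non-trivial, since an endomorphism of $\Gamma_{\overline{k}}$ has at most one lift to a given deformation. Hence some element of the maximal ideal of $E_0$ has non-zero image in $\overline{k}[t]/(t^2)$.

The ring $W$ contains $1/3$ and the cube roots of unity. So this element is a sum of eigenvectors of $\mu$ in the maximal ideal. Let $u$ be one of them with non-zero image in $\overline{k}[t]/(t^2)$. Then the constant term of $\rho(u)$ is divisible by $\pi$ and its linear coefficient is a unit, which proves the lemma.
\end{proof}

We fix such an element $u$, and write $T=\rho(u)$. For $s\ge 1$, put $\Lambda_s=\cO_K+\pi^s\cO_F\subset\cO_D$. We use the following case of Gross's theory of quasi-canonical liftings, in which the quadratic extension $F/K$ is unramified and $K$ has residue field $\F_2$.

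\begin{thm}[{\cite[Proposition 5.3]{Gro}, see also \cite{Wew}}]\label{thm:Gross}
For every $s\ge 1$, there exist a totally ramified extension $L_s$ of $\breve{K}$ of degree $3\cdot 2^{s-1}$ and a local $\cO_{\breve{K}}$-algebra homomorphism $z_s\colon B\to\cO_{L_s}$ with the following properties. The element $z_s(t)$ is a uniformizer of $L_s$, and every element of $\Lambda_s$ lifts to an endomorphism of the deformation classified by $z_s$.
\end{thm}

Since $[L_s:\breve{K}]>1$, the element $z_s(T)$ is also a uniformizer of $L_s$. Therefore the kernel of $z_s$ is generated by an Eisenstein polynomial $P_s(T)\in\cO_{\breve{K}}[T]$ of degree $3\cdot 2^{s-1}$. Put
\[
 B'=B/(P_1P_2).
\]

\begin{lem}\label{lem:thick}
\begin{enumerate}
 \item The homomorphism $\rho'\colon E_0\to B'$ induced by $\rho$ satisfies $\rho'\circ g=\rho'$ for every $g\in V$.
 \item The image of $T^{12}$ in $B'/2B'$ is non-zero.
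\end{enumerate}
\end{lem}

\begin{proof}
The polynomials $P_1$ and $P_2$ are non-associate prime elements of the factorial ring $B$. Hence $(z_1,z_2)$ embeds $B'$ into $\cO_{L_1}\times\cO_{L_2}$. Both $\sqrt{-1}$ and $\sqrt{-3}=1+2\omega$ are units of $\Lambda_2=\cO_K+2\cO_F$, which is contained in $\Lambda_1$. By \eqref{eq:fixed}, the points $z_1\circ\rho$ and $z_2\circ\rho$ are fixed by $V$. This proves (i).

For (ii), write $P_1=T^3+\pi b_1(T)$ and $P_2=T^6+\pi b_2(T)$, where $b_1(0)$ and $b_2(0)$ are units. Then
\[
 P_1P_2\equiv T^9+\pi T^3\bigl(b_2(T)+T^3b_1(T)\bigr)\pmod{\pi^2},
\]
and $b_2(T)+T^3b_1(T)$ is a unit of $B$. Thus $T^{12}$ is a unit multiple of $\pi T^6$ in $B'/2B'=B'/\pi^2B'$. This ring is a free $\cO_{\breve{K}}/\pi^2$-module with basis $1,T,\ldots,T^8$. Hence $\pi T^6$ is non-zero in it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $p=2$]
Let $\theta\colon E_0/2\to B'/2B'$ be the reduction of $\rho'$. Its target is an artinian ring. Let $f\in\fm$ be the reduction of
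\[
 \prod_{g\in V}g(u^3).
\]
The element $u^3$ is fixed by $\mu$, and $\mu$ commutes with $V$. Hence $f$ is fixed by both $V$ and $\mu$. By Lemma \ref{lem:thick}, $\theta$ is $V$-invariant and $\theta(f)=T^{12}\neq 0$. Together with Lemma \ref{lem:admissible-two}, this shows that the assumptions of Proposition \ref{prop:reduction} are satisfied. The proof of Theorem \ref{thm:main} is now complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB}
T.~Barthel and A.~Beaudry, \emph{Chromatic structures in stable homotopy theory}, Handbook of Homotopy Theory, CRC Press, 2020, 163--220.

\bibitem{BSSW}
T.~Barthel, T.~M.~Schlank, N.~Stapleton and J.~Weinstein, \emph{On the rationalization of the $K(n)$-local sphere}, arXiv:2402.00960.

\bibitem{Orbits}
A.~Beaudry, N.~Downey, C.~McCranie, L.~Meszar, A.~Riddle and P.~Rock, \emph{Computations of orbits for the Lubin--Tate ring}, J. Homotopy Relat. Struct. \textbf{14} (2019), 691--718.

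\bibitem{BGH}
A.~Beaudry, P.~G.~Goerss and H.-W.~Henn, \emph{Chromatic splitting for the $K(2)$-local sphere at $p=2$}, Geom. Topol. \textbf{26} (2022), 377--476.

\bibitem{Beh}
M.~Behrens, \emph{The homotopy groups of the $E(2)$-local sphere at $p>3$, revisited}, Adv. Math. \textbf{230} (2012), 458--492.

\bibitem{Ben91}
D.~J.~Benson, \emph{Representations and cohomology II}, Cambridge Studies in Advanced Mathematics, vol.~31, Cambridge University Press, 1991.

\bibitem{Ben95}
D.~J.~Benson, \emph{Cohomology of modules in the principal block of a finite group}, New York J. Math. \textbf{1} (1995), 196--205.

\bibitem{BCR}
D.~J.~Benson, J.~F.~Carlson and G.~R.~Robinson, \emph{On the vanishing of group cohomology}, J. Algebra \textbf{131} (1990), 40--73.

\bibitem{DL}
A.~Dotto and B.~V.~Le~Hung, \emph{Cohomology of $p$-adic Chevalley groups}, arXiv:2507.13500.

\bibitem{Dri}
V.~G.~Drinfeld, \emph{Elliptic modules}, Mat. Sb. (N.S.) \textbf{94(136)} (1974), 594--627.

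\bibitem{GHM}
P.~G.~Goerss, H.-W.~Henn and M.~Mahowald, \emph{The rational homotopy of the $K(2)$-local sphere and the chromatic splitting conjecture for the prime $3$ and level $2$}, Doc. Math. \textbf{19} (2014), 1271--1290.

\bibitem{Gro}
B.~H.~Gross, \emph{On canonical and quasi-canonical liftings}, Invent. Math. \textbf{84} (1986), 321--326.

\bibitem{Hen}
H.-W.~Henn, \emph{Centralizers of elementary abelian $p$-subgroups and mod-$p$ cohomology of profinite groups}, Duke Math. J. \textbf{91} (1998), 561--585.

\bibitem{HKM}
H.-W.~Henn, N.~Karamanov and M.~Mahowald, \emph{The homotopy of the $K(2)$-local Moore spectrum at the prime $3$ revisited}, Math. Z. \textbf{275} (2013), 953--1004.

\bibitem{KS}
M.~B.~Kang and A.~Salch, \emph{The mod $p$ cohomology of the Morava stabilizer group at large primes}, arXiv:2410.24171.

\bibitem{Koh}
J.~Kohlhaase, \emph{On the Iwasawa theory of the Lubin--Tate moduli space}, Compos. Math. \textbf{149} (2013), 793--839.

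\bibitem{Laz}
M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{26} (1965).

\bibitem{Lub}
J.~Lubin, \emph{Finite subgroups and isogenies of one-parameter formal Lie groups}, Ann. of Math. (2) \textbf{85} (1967), 296--302.

\bibitem{LT65}
J.~Lubin and J.~Tate, \emph{Formal complex multiplication in local fields}, Ann. of Math. (2) \textbf{81} (1965), 380--387.

\bibitem{LT66}
J.~Lubin and J.~Tate, \emph{Formal moduli for one-parameter formal Lie groups}, Bull. Soc. Math. France \textbf{94} (1966), 49--59.

\bibitem{Qui}
D.~Quillen, \emph{The spectrum of an equivariant cohomology ring I, II}, Ann. of Math. (2) \textbf{94} (1971), 549--572, 573--602.

\bibitem{SY}
K.~Shimomura and A.~Yabe, \emph{The homotopy groups $\pi_*(L_2S^0)$}, Topology \textbf{34} (1995), 261--289.

\bibitem{Sym}
P.~Symonds, \emph{The Tate--Farrell cohomology of the Morava stabilizer group $S_{p-1}$ with coefficients in $E_{p-1}$}, Contemp. Math., vol.~346, Amer. Math. Soc., 2004, 485--492.

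\bibitem{Wew}
S.~Wewers, \emph{Canonical and quasi-canonical liftings}, Ast\'erisque \textbf{312} (2007), 67--86.

\end{thebibliography}

\end{document}
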